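\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}

\newcommand{\eps}{\varepsilon}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\RR{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\ZZ{\mathbb{Z}}
\def\B{\mathcal{B}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\I{\mathcal{I}}
\def\K{\mathcal{K}}
\def\oT{\overline{T}}
\def\hh{\mathfrak{h}}

\title{\huge Non-coexistence in first passage percolation\\ with two unequal speeds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent
{\bf Abstract:}
Two infections compete for the vertices of $\ZZ^d$, $d\geq 2$. Both spread by i.i.d. first passage percolation, and one is faster than the other by a constant factor. We prove that, whatever this factor, almost surely only one of them grows without bound. For exponential passage times, this is the conjecture of H\"aggstr\"om and Pemantle on the two-type Richardson model. The proof covers all log-concave laws, and shows that both infections reach distance $n$ with probability at most $C/n$.

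\section{Introduction}

\subsection{First definitions and main results}

Let $d\geq2$. The nearest neighbour edges of $\ZZ^d$ carry i.i.d. passage times $t(e)$ of law $F$. Paths are self-avoiding. A path $\pi$ has $|\pi|$ edges and passage time $T(\pi)=\sum_{e\in\pi}t(e)$, and $T(x,y)$ is the least passage time of a path from $x$ to $y$. We write $|x|=\|x\|_1$.

We suppose that $F$ has a density $f$ which is positive on an interval $]a,a'[\,\subset\,]0,+\infty[$ and vanishes elsewhere. We also suppose that there are $c,C>0$ such that $h(u)=f(F^{-1}(u))$ satisfies, for $0<u<1$,
\begin{equation}
h(u)\geq c\min(u,1-u),\qquad h(u')\leq C\,h(u)\quad\textrm{if }|u'-u|\leq \tfrac12\min(u,1-u). \tag{H}
\end{equation}
Exponential, uniform and gamma laws satisfy (H). So does every log-concave density on $[0,+\infty[$, because $h$ is then concave. Under (H), geodesics exist and are unique a.s., and the time constant $\mu(x)=\lim_n T(0,nx)/n$ extends to a norm on $\RR^d$. We set $\B(x,R)=\{y\,|\,\mu(y-x)\leq R\}$ and $\hat x=x/\mu(x)$.

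Fix $\rho\in\,]0,1[$ and two disjoint, finite, non-empty sets $A_1,A_2\subset\ZZ^d$. At time $0$, the vertices of $A_1$ have the \emph{fast} type, those of $A_2$ have the \emph{slow} type, and the others are healthy. An infected vertex keeps its type forever. It transmits this type across an edge $e$ after a delay $\rho\,t(e)$ if it is fast and $t(e)$ if it is slow, provided that the other endpoint is still healthy.

\begin{thm}[Non-coexistence]
\label{thmmain}
Suppose that (H) holds. For every $\rho\in\,]0,1[$ and all $A_1,A_2$ as above, there exists $C$ such that
$$\forall n\geq1\,,\quad \PP[\textrm{both types infect a vertex outside }\B(0,n)]\,\leq\,\frac Cn\,.$$
In particular, a.s. exactly one type infects infinitely many vertices.
\end{thm}

In the two-type Richardson model, a healthy vertex receives type $i$ at rate $\lambda_i$ times its number of neighbours of type $i$. The time $t(e)$ is used only by the endpoint of $e$ which is infected first. Hence, for $\lambda_1>\lambda_2$, this Markov process is the one above, with $F$ exponential of parameter $\lambda_2$ and $\rho=\lambda_2/\lambda_1$. Coexistence for equal rates is known \cite{HP98,GM05,Hoffman,DH06a}, so Theorem \ref{thmmain} yields the following statement.

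\begin{thm}[The H\"aggstr\"om--Pemantle conjecture]
\label{thmHP}
Start the two-type Richardson model on $\ZZ^d$, $d\geq2$, with one vertex of each type. Both types grow without bound with positive probability if and only if $\lambda_1=\lambda_2$.
\end{thm}

The growth is thus governed by a single winner. Let $s(x)$ be the infection time of $x$.

\begin{thm}[Shape theorem for two types]
\label{thmshape}
Suppose that (H) holds. A.s., one of the following occurs as $|x|\to\infty$.
\begin{itemize}
\item[(i)] All but finitely many vertices are fast, and $s(x)/\mu(x)\to\rho$.
\item[(ii)] All but finitely many vertices are slow, and $s(x)/\mu(x)\to1$.
\end{itemize}
\end{thm}

Our main tool is a quantitative form of the strict triangle inequality for $\mu$.

\begin{prop}
\label{propconv}
Suppose that (H) holds. There exist $\alpha\in\,]0,1]$ and $C$ such that, whenever $x\neq0$ and $x+y\neq0$,
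$$\big|\hat x-\widehat{x+y}\big|\,\leq\,C\left(\frac{\mu(x)+\mu(y)-\mu(x+y)}{\mu(x)}\right)^{\alpha}.$$
\end{prop}

\begin{rem}
No unproved property of the limit shape is assumed. Hypothesis (H) is needed for Proposition \ref{propconv}. We do not treat laws with atoms, and in particular we do not treat infinite passage times.
\end{rem}

\subsection{State of the art in competing growth}

For one type, the shape theorem goes back to Richardson \cite{Richardson}, Cox and Durrett \cite{CD} and Kesten \cite{Kesten86}. Cerf and Th\'eret \cite{CT} proved a weak form of it with no moment condition and with possibly infinite passage times. These theorems locate the infected set up to an error $o(n)$. For two types this precision is not enough. A fast type which leads by a distance of order $n$ surrounds its opponent, but a fast type hidden within the error term might conceivably follow the slow front forever.

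H\"aggstr\"om and Pemantle \cite{HP98} introduced the two-type model, conjectured Theorem \ref{thmHP}, and proved coexistence for equal rates when $d=2$. Garet and Marchand \cite{GM05} and Hoffman \cite{Hoffman} extended this half of the conjecture to every dimension. Deijfen and H\"aggstr\"om \cite{DH06a} showed that the finite initial sets are irrelevant, unless one of them encloses the other.

The closest result to ours is that of H\"aggstr\"om and Pemantle \cite{HP00}: coexistence is impossible for all ratios $\lambda_2/\lambda_1$ outside a countable set. Their proof couples all the ratios, and it does not apply to any prescribed ratio. Monotonicity in the ratio cannot be taken for granted, since it fails on other graphs \cite{DH06b}. Garet and Marchand \cite{GM08} proved that two unequal types cannot both have positive density. Ahlberg, Deijfen and Hoffman \cite{ADH} proved the conjecture in the half-plane. We know of no earlier proof on $\ZZ^d$, for any $d\geq2$.

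Concerning the limit shape, a recent preprint of OpenAI \cite{OpenAI} proves strict convexity and differentiability for exponential passage times on $\ZZ^2$. Janjigian, Rassoul-Agha and Sepp\"al\"ainen \cite{JRS} adapted the differentiability argument to the planar corner growth model. That argument combines characteristic scales, a change of measure and path counting with the BK inequality, and so does Section \ref{secdev} below. We need a modulus of convexity in every dimension, and we use no result from these papers.

Several other ideas are borrowed. Newman \cite{Newman} showed that curvature makes geodesics straight, and Lemma \ref{lemstraight} is his argument. The resampling of Section \ref{secmod} is in the spirit of van den Berg and Kesten \cite{BK93}. Lemma \ref{lemchen} is an approximate version of a convexity theorem of Chen \cite{Chen}. Cutting geodesics into pieces comes from Kesten \cite{Kesten86} and Alexander \cite{Alexander}. The observation that polynomial growth makes most entropy increments small is used in \cite{BDKY}.

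\subsection{Useful results}

The letters $c,C$ denote positive constants which may change from line to line. They depend on $d$ and $F$, and in Section \ref{seccomp} also on $\rho,A_1,A_2$. Further dependences appear as indices.

By (H), the hazard rate of $F$ is bounded below beyond the median $m_F$. Hence
\begin{equation}
\label{eqres}
\sup_{0\leq s<a'}\EE[t(e)-s\,|\,t(e)>s]<\infty\,,
\end{equation}
and $F$ has an exponential moment. Iterating (H) gives $h(u)\leq C\min(u,1-u)^{-C}$. Let $\varphi$ be the increasing map which sends the standard Gaussian law to $F$. By (H) and the usual Gaussian tail estimates,
\begin{equation}
\label{eqphi}
\varphi'(g)\leq C(1+|g|)\,,\qquad c\,\varphi'(g)\leq\varphi'(g')\leq C\varphi'(g)\quad\textrm{if }|g-g'|\leq (1+|g|)^{-1}.
\end{equation}
Since $F$ has no atom, counting paths gives, for all $k\geq 1$,
\begin{equation}
\label{eqpeierls}
\PP\Big[\exists\,\pi\textrm{ from }0\,:\,|\pi|=k\,,\ \sum_{e\in\pi}\min(t(e),m_F)\leq ck\ \textrm{ or }\ T(\pi)\geq Ck\Big]\leq2e^{-k}.
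\end{equation}

\begin{thm}[Kesten \cite{Kesten93}, Alexander \cite{Alexander}]
\label{thmKA}
Suppose that $F(\{0\})=0$ and that $F$ has an exponential moment. For $|x|\geq2$ and $0\leq u\leq c|x|$,
$$\PP\big[|T(0,x)-\EE T(0,x)|\geq u|x|^{1/2}\big]\leq Ce^{-cu},\qquad 0\leq\EE T(0,x)-\mu(x)\leq C|x|^{1/2}\log|x|\,.$$
\end{thm}

Let $\Omega_n$ be the event that all paths $\pi$ and all vertices $u,v$ within distance $n^2$ of $0$ satisfy
$$c|\pi|-\log^2n\leq T(\pi)\leq C(|\pi|+\log^2n)\,,\qquad|T(u,v)-\mu(v-u)|\leq C|v-u|^{1/2}\log^2n\,.$$
By (\ref{eqpeierls}) and Theorem \ref{thmKA}, $\PP[\Omega_n^c]$ decays faster than any power of $n$. In expectations of variables whose second moment is polynomial in $n$, we discard $\Omega_n^c$ by the Cauchy--Schwarz inequality.

We use the Harris inequality, and the following consequence of the BK inequality (Theorem 4.8 in \cite{Kesten86}).

\begin{thm}[Disjoint paths]
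\label{thmBK}
For $i\leq N$ and each path $\pi$, let $X_i(\pi)\geq0$ be a non-increasing function of $T(\pi)$. Then
$$\EE\Big[\sup_{\pi_1,\dots,\pi_N\ \mathrm{edge\ disjoint}}\ \prod_iX_i(\pi_i)\Big]\leq\prod_i\EE\Big[\sup_\pi X_i(\pi)\Big].$$
\end{thm}

The last result is the Bou\'e--Dupuis formula with F\"ollmer's optimal drift, see \cite{BD,Lehec}.

\begin{thm}[Variational formula]
\label{thmBD}
Let $(g_s)$ be a standard Brownian motion in $\RR^N$, with semigroup $(P_s)$, and let $\Psi$ be bounded and Lipschitz. Then
$$\log\EE e^{\Psi(g_1)}=\max_u\ \EE\Big[\Psi\Big(g_1+\int_0^1u_s\,ds\Big)-\frac12\int_0^1\|u_s\|_2^2\,ds\Big],$$
where $u$ runs over the progressively measurable processes. The maximum is attained by $u_s=\nabla\log P_{1-s}e^\Psi(g_s+\int_0^su)$.
\end{thm}

\subsection{Organization of the proofs}

In Section \ref{seccomp} we admit Proposition \ref{propconv} and prove Theorems \ref{thmmain} and \ref{thmshape}. At most vertices, a bounded lead allows the fast type to surround the slow one. A long coexistence therefore offers many places where a local modification ends it, and the place can be recovered afterwards.

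In Section \ref{secdev} we study the lower deviations of the passage time. We find many scales at which an arbitrarily large gain, measured in the natural unit, has a probability bounded below. In Section \ref{secconv} we prove Proposition \ref{propconv}. If the limit shape were nearly flat at such a scale, a long geodesic could keep an extreme direction. We cut the lattice across this geodesic and insert a slab which contains a very quick path in another direction. The geodesic has to benefit from this path, but cannot follow it.

\section{Competition}
\label{seccomp}

Proposition \ref{propconv} is admitted in this section. Let $\tau(x)=T(A_2,x)$. The \emph{lineage} of a vertex is the path along which it was infected. No transmission across $e$ takes longer than $t(e)$, so $|s(x)-s(y)|\leq T(x,y)$, and thus $s\leq\tau$. As $F$ has a density, a.s. there are no ties, and $s(x)<\tau(x)$ for every fast vertex $x$.

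\subsection{Good vertices}

Let $G(x,R)$ be the event that $|T(u,v)-\mu(v-u)|\leq R^{2/3}$ for all vertices $u,v\in\B(x,10R)$. Given a large integer $L$, we call $x$ \emph{good} if $G(x,2^iL)$ occurs for all $i\geq0$.

\begin{lem}
\label{lemgood}
If $L$ is large enough then, with probability at least $1-C/n$, every path with $n$ edges starting in $A_1$ has at most $n/10$ vertices which are not good.
\end{lem}

\begin{proof}
Let $R=2^iL$ and tile $\ZZ^d$ by cubes of side $R$. For a cube of centre $z$, take $R_1=CR$ such that $\B(z,R_1)$ contains $\B(x,10R)$ for all $x$ in the cube. Call the cube \emph{correct} if the times computed inside $\B(z,20R_1)$ are within $R^{2/3}$ of $\mu$ for all pairs of vertices of $\B(z,4R_1)$. In this case the geodesics between vertices of $\B(z,R_1)$ stay in $\B(z,4R_1)$, so $G(x,R)$ holds throughout the cube. By Theorem \ref{thmKA} and (\ref{eqpeierls}), a cube is incorrect with probability at most $\exp(-R^{1/7})$.

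A union bound deals with all $R>n^{1/(2d+2)}$. For smaller $R$, let $k=\lceil n/R^{d+1}\rceil\geq\sqrt n$. The path lies in a connected union of at most $Ck$ cubes of side $R^{d+1}$, and there are at most $C^k$ such unions. Inside one of them, there are at most $(CR^{d^2})^k$ ways to choose $k$ cubes of side $R$. Among the chosen cubes, $ck$ are independent. So the probability that some path meets $k$ incorrect cubes is at most $(CR^{d^2}e^{-cR^{1/7}})^k\leq e^{-k}$. Otherwise, $G(\cdot,R)$ fails at no more than $kR^d\leq2n/R$ vertices of the path. Summing over $R$ gives $4n/L$.
\end{proof}

\begin{lem}
\label{lemstraight}
Let $x$ be good and $R=2^iL$. Let $y$ be a vertex of $\B(x,3R)$ such that $\B(y,R)\cap A_2=\emptyset$. Then the geodesic from $A_2$ to $y$ has a vertex $y_0$ with $|y-R\hat y-y_0|\leq CR^{1-\alpha/3}$.
\end{lem}

\begin{proof}
Let $o\in A_2$ be the origin of the geodesic, and let $j_1$ be the largest $j$ with $2^jR\leq\mu(y-o)$. For $0\leq j\leq j_1$, let $y_j$ be the last vertex of the geodesic with $\mu(y-y_j)\geq2^jR$. Set $y_{j_1+1}=o$. The vertices $y_{j+1},y_j,y$ lie in this order on a geodesic, so $G(x,2^jR)$ gives
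$$\mu(y-y_j)+\mu(y_j-y_{j+1})-\mu(y-y_{j+1})\leq3(2^jR)^{2/3}.$$
By Proposition \ref{propconv}, the directions of $y-y_j$ and $y-y_{j+1}$ differ by at most $C(2^jR)^{-\alpha/3}$. We sum over $j$. Finally $|\widehat{y-o}-\hat y|\leq C/R$ and $\mu(y-y_0)=R+O(1)$.
\end{proof}

\subsection{Escape of the fast type}

The next lemma is deterministic. Primes refer to a second family of passage times $t'$.

\begin{lem}
\label{lemescape}
Let $L$ be large enough. For every $M>0$ there exist $D$ and $C_*$ with the following property. Suppose that, for the times $t$, the vertex $x$ is good and fast, with lineage $\pi$, and that $\mu(x)\geq D$. Suppose that
\begin{itemize}
\item $t'\leq t$ on $\pi$, and $T'(\pi)\leq T(\pi)-L/\rho$;
\item $t'\geq t$ outside $\pi$, with equality inside $\B(x,D)$, and $\sum_e(t'(e)-t(e))^+\leq M$.
\end{itemize}
Then, for the times $t'$, the slow type stays in $\B(0,C_*\mu(x))$.
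\end{lem}

\begin{proof}
In this proof the types are those of $t'$, while $\tau$ and the geodesics are those of $t$. We write $\pi_z$ for the part of a path $\pi$ up to $z$.

We first show that all the vertices of $\pi$ are fast. If not, let $z$ be the slow vertex of $\pi$ which is infected earliest, and let $z_1$ be the first slow vertex along $\pi$. The lineage of $z$ uses no edge of $\pi$, so $s'(z)\geq\tau(z)$. But $s'(z_1)\leq\rho T(\pi_{z_1})\leq\rho T(\pi_z)<\tau(z)$, a contradiction.

Slow lineages thus avoid $\pi$, and the \emph{lead} $g=\tau-s'$ is non-positive at every slow vertex. Induction along a path gives the following rule. Let $\gamma$ start at a fast vertex $z$, and suppose that
\begin{equation}
\label{eqlead}
g(z)+\tau(v)-\tau(z)-\rho T'(\gamma_v)>0\qquad\textrm{for all }v\in\gamma\,.
\end{equation}
Then every $v\in\gamma$ is fast, and $g(v)$ is at least the left hand side of (\ref{eqlead}).

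Let $\beta=(1-\rho)/8$, and let $x_i$ be a vertex closest to $x+(2^i-1)L\hat x$. We claim that $x_i$ is fast and that $g(x_i)\geq\beta2^iL$. For $i=0$ we have $g(x)\geq L$. Suppose that the claim holds for $i$, and set $R=2^iL$. By Lemma \ref{lemstraight} and $G(x,R)$, the geodesic from $A_2$ to $x_{i+1}$ has a vertex $y_0$ with
$$T(x_i,y_0)\leq CR^{1-\alpha/3},\qquad R/2\leq T(y_0,x_{i+1})\leq2R\,.$$
We follow the geodesic from $x_i$ to $y_0$, then the one from $y_0$ to $x_{i+1}$. Both stay in $\B(x,10R)$. Along the second one, $\tau$ increases exactly as the passage time. The total loss in (\ref{eqlead}) is therefore at most $2T(x_i,y_0)+2M\mathbf 1_{\{10R\geq D\}}$. This is less than $\beta R$ if $L$ and then $D$ are large. The gain along the second geodesic is at least $(1-\rho)R/2\geq2\beta R$, which proves the claim.

Taking the first $i$ with $2^iL\geq2\mu(x)$, we obtain a fast vertex $z$ with $\mu(z)\leq C\mu(x)$ and
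\begin{equation}
\label{eqmacro}
\mu(z)\geq\mu(x)\,,\qquad g(z)\geq\beta\mu(z)/2\,.
\end{equation}
Let $\delta=\beta/12$. Let $z$ be any fast vertex satisfying (\ref{eqmacro}), and let $z'$ be a vertex of $\B(2z,\delta\mu(z))$. We use $G(x,R)$ with $\mu(z)\leq R<2\mu(z)$. For $D$ large, it gives $\tau(z')-\tau(z)\geq T(z,z')-3\delta\mu(z)$. Hence $\tau(v)-\tau(z)\geq T(z,v)-3\delta\mu(z)$ for every $v$ on the geodesic from $z$ to $z'$. Along this geodesic, the left hand side of (\ref{eqlead}) is at least
$$\beta\mu(z)/4-M+(1-\rho)T(z,v)\,.$$
So $z'$ is fast and satisfies (\ref{eqmacro}).

Each such step doubles the radius and can turn the direction by a fixed angle. After a number $j$ of steps which depends only on $\delta$ and $\mu$, we reach all the vertices $v$ with $2^j\mu(z)\leq\mu(v)\leq2^j\mu(z)+C$. No slow lineage can cross this shell.
\end{proof}

\subsection{Local modification}
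\label{secmod}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Let $\mathcal A_n$ be the event of the theorem. Fix $L$ as in Lemmas \ref{lemgood} and \ref{lemescape}. By counting paths, we can choose $\delta>0$ such that, with probability at least $1-Ce^{-k}$, every path with $k$ edges from $A_1$ has at most $k/10$ edges with $t(e)<a+2\delta$. Choose an integer $K\geq2L/(\rho\delta)$ and set $M=10CK$, with $C$ as in (\ref{eqpeierls}). Take $D$ and $C_*$ from Lemma \ref{lemescape}, with $D$ large compared with $K$ and $M/\rho$.

A pair $(x,J)$, made of a vertex and a set of edges, is \emph{admissible} if the following holds:
\begin{itemize}
\item $x$ is fast and good, and $D\leq\mu(x)\leq n/C_*$;
\item the last $K$ edges of the lineage of $x$ have total time at most $M$;
\item $J$ is the set of those among them with $t(e)\geq a+2\delta$, and $|J|\geq K/2$.
\end{itemize}
On $\mathcal A_n$ there is a fast lineage with $k=\lfloor cn\rfloor$ edges, and it lies in $\B(0,n/C_*)$ if $c$ is small. We discard an event of probability at most $C/n$. Then at most $k/10$ vertices of this lineage are not good, at most $k/10$ violate the second condition, and at most $k/5$ violate the third. So there are at least $k/2$ admissible pairs when $n$ is large.

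Let $t^*$ be an independent copy of $t$. Let $t^J$ be equal to $t^*$ on $J$ and to $t$ elsewhere. Exchanging $t$ and $t^*$ on $J$ preserves their joint law. Therefore
\begin{equation}
\label{eqcount}
\frac k2\Big(\PP[\mathcal A_n]-\frac Cn\Big)F([a,a+\delta])^K\leq\sum_{(x,J)}\PP\big[\mathcal A_n,\ (x,J)\textrm{ admissible},\ t^*\leq a+\delta\textrm{ on }J\big]=\EE|\mathcal N|\,,
\end{equation}
where $\mathcal N$ is the set of the pairs $(x,J)$ such that $t^J\in\mathcal A_n$, $(x,J)$ is admissible for $t^J$, and $t\leq a+\delta$ on $J$.

Suppose that $\mathcal N$ contains $(x,J)$ and $(x',J')$ with $\mu(x-x')\geq2D$. The competitions driven by $t^J$ and $t^{J'}$ coincide up to the first time $s_0$ at which an endpoint of an edge of $J\cup J'$ is infected. By symmetry we may suppose that this edge belongs to $J$. For the times $t^J$, the vertex $x$ is then infected by time $s_0+M$. Since $x$ is good, the fast type needs a time at least $\rho D/2>M$ to go from $J'$ to $x$. Hence the lineage of $x$ avoids $J'$.

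Lemma \ref{lemescape} now applies to the two families $t^J$ and $t^{J'}$. It shows that $t^{J'}\notin\mathcal A_n$, a contradiction. All the pairs of $\mathcal N$ are thus located in one ball of radius $2D$. So $|\mathcal N|$ is bounded by a constant, and (\ref{eqcount}) gives $\PP[\mathcal A_n]\leq C/n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmshape}]
By Theorem \ref{thmmain}, a.s. all the vertices outside some box have the same type. If they are slow, then $s=\tau$ outside the box. If they are fast, then $s(x)\geq\rho T(A_1,x)$. Following the geodesic from $0$ to $x$ after its last visit to the box, we also get $s(x)\leq\rho T(0,x)+O(1)$. In both cases the shape theorem for one type concludes.
\end{proof}

\section{Lower deviations}
\label{secdev}

From now on there is a single type. Let $\ell$ be a linear form whose maximum on $\B(0,1)$ equals $1$. \emph{All the constants below are uniform in $\ell$.} We set $H_k=\{\ell\geq k\}$. The \emph{excess} of a path $\pi$ from $u$ to $v$ is $\oT(\pi)=T(\pi)-\ell(v-u)$, and $\oT(u,v)=T(u,v)-\ell(v-u)$. An index, as in $\oT_\Sigma$, restricts the paths to a set of edges or of vertices. We define
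$$\Delta(y)=\EE[\oT(0,y)^+]\,,\qquad Z_\lambda(y)=\EE e^{-\lambda\oT(0,y)},\qquad\psi_y(\lambda)=\frac1\lambda\log Z_\lambda(y)\,,\qquad\psi_y(0)=-\EE\oT(0,y)\,.$$
The function $\Delta$ is subadditive, and $\Delta(y)\geq-\psi_y(0)\geq(\mu-\ell)(y)\geq0$. The function $\psi_y$ is non-decreasing. By the Harris inequality, $Z_\lambda(y+y')\geq Z_\lambda(y)Z_\lambda(y')$.

\subsection{Laplace transforms}

\begin{lem}
\label{lemchen}
There exists $c_0\in\,]0,1]$ such that for every $p\geq1$, for all $\lambda$ small enough, all $|y|\leq\lambda^{-p}$ and all $1\leq K\leq p$,
$$\psi_y(K\lambda)-\psi_y(0)\geq c_0K\big(\psi_y(\lambda)-\psi_y(0)\big)-1\,.$$
In particular, with $K_0=2/c_0$,
\begin{equation}
\label{eqchen}
\EE\oT(0,y)\leq\psi_y(K_0\lambda)-2\psi_y(\lambda)+1\,.
\end{equation}
\end{lem}

\begin{proof}
Write $t(e)=\varphi(g_e)$ with $g$ Gaussian, and let $L=\log(1/\lambda)$. Let $T^\circ(g)$ be the passage time from $0$ to $y$ inside the box of radius $\lambda^{-2p}$, after each $g_e$ has been projected on $[-L,L]$. Define $\psi^\circ$ from $T^\circ$.

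We check that $\psi^\circ-\psi_y=o(1)$ at $0$, $\lambda$ and $K\lambda$. By (\ref{eqpeierls}), the geodesic leaves the box with probability at most $\exp(-c\lambda^{-2p})$. This is negligible compared with $\lambda\,\EE e^{-\kappa T(0,y)}\geq\lambda e^{-C|y|}$ for $\kappa\leq K\lambda$. Next, raising $t(e)$ from $0$ increases a passage time by at most $t(e)$. So when the Gaussian measure is tilted by $e^{-\kappa T}$, with or without the projection, each $g_e$ has a density at most $2$ with respect to its original law. The projection thus acts with tilted probability $O(\lambda^{-2pd}e^{-L^2/2})=o(\lambda)$. At $0$ we use the Cauchy--Schwarz inequality.

We apply Theorem \ref{thmBD} to $-\lambda T^\circ$. Let $u$ be the optimal drift, $v=-\int_0^1u$ and $\mathcal E=\frac12\EE\int_0^1\|u\|_2^2$. The partial derivatives of $T^\circ$ lie in $[0,CL]$, so $0\leq v_e\leq C\lambda L$. With $G=\EE[T^\circ(g)-T^\circ(g-v)]$, we have
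\begin{equation}
\label{eqG}
0\leq\psi^\circ(\lambda)-\psi^\circ(0)=G-\mathcal E/\lambda\,.
\end{equation}
Let $1\leq J\leq K$, and let $\pi$ be optimal for $g-v$. When all the $|g_e|$ are at most $L-1$, (\ref{eqphi}) gives, for some $c_1\in\,]0,1]$,
\begin{align*}
T^\circ(g-v)-T^\circ(g-Jv)&\geq\sum_{e\in\pi}\big(\varphi(g_e-v_e)-\varphi(g_e-Jv_e)\big)\\
&\geq c_1(J-1)\sum_{e\in\pi}\big(\varphi(g_e)-\varphi(g_e-v_e)\big)\geq c_1(J-1)\big(T^\circ(g)-T^\circ(g-v)\big).
\end{align*}
The opposite event contributes $o(1)$ to the expectations. We now use the drift $Ju$ for $-K\lambda T^\circ$. Since $\mathcal E/\lambda\leq G$,
$$\psi^\circ(K\lambda)-\psi^\circ(0)\geq c_1JG-\frac{J^2\mathcal E}{K\lambda}-o(1)\geq\Big(c_1J-\frac{J^2}K\Big)G-o(1)\,.$$
If $c_1K\geq2$, the choice $J=c_1K/2$ and (\ref{eqG}) give the lemma with $c_0=c_1^2/4$. Otherwise $c_0K\leq1$, and the monotonicity of $\psi_y$ is enough.
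\end{proof}

\subsection{Growth of the fluctuations}

\begin{prop}
\label{propfluct}
There exists $c>0$ such that $\EE|T(0,H_n)-n|\geq n^c$ for all large integers $n$.
\end{prop}

We denote the mutual information by $\I$. We need one preliminary lemma.

\begin{lem}
\label{lemsum}
For every $A>0$ there exists $c_A>0$ such that the following holds. If $(X_1,X_2)$ has a density on $\RR^2$ and $\I(X_1;X_2)\leq A$, then $\I(X_1+X_2;X_1)+\I(X_1+X_2;X_2)\geq c_A$.
\end{lem}

\begin{proof}
Make both marginals uniform on $[0,1]$ by increasing maps, and let $p$ be the resulting density. Then $\int p\log^+p\leq A+1$, so $\{p\leq D\}$ has probability at least $1/2$ for $D=e^{2A+2}$. Divide the unit square into $q^2$ squares, with $q=\lceil16D\rceil$, and group them into $2q-1$ increasing diagonals. Two independent samples both fall in $\{p\leq D\}$ and in the same diagonal with probability at least $1/(8q)$. They both fall in $\{p\leq D\}$ and in the same square with probability at most $D/q^2\leq1/(16q)$.

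Let $\xi_i$ be the difference between the two samples of $X_i$, and let $\xi=\xi_1+\xi_2$. We have shown that $\PP[\xi_1>0,\xi_2>0]\geq1/(32q)$. Moreover
$$\PP[\xi_1>0,\xi>0]+\PP[\xi_2>0,\xi>0]=\tfrac12+\PP[\xi_1>0,\xi_2>0]\,.$$
If $X_1+X_2$ and $X_i$ were independent, the $i$-th term on the left would equal $1/4$. So for some $i$ their joint law is at total variation distance at least $1/(128q)$ from the product law. Pinsker's inequality concludes.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propfluct}]
Let $\gamma$ be the geodesic from $0$ to $H_n$, and $\gamma^k$ its part up to its first vertex in $H_k$. Let $E_k$ be the set of the edges having an endpoint outside $H_k$, and let $\F_k$ be generated by their times. For $k\leq m$, let $\hh(k,m)$ be the Shannon entropy of $\gamma^k$ given $\F_m$. The path $\gamma^k$ is determined by $\F_k$ and by its endpoint, whose norm has mean at most $Cn$. Hence
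\begin{equation}
\label{eqent}
0\leq\hh(k,m)\leq C\log n\,.
\end{equation}
The \emph{block} of an interval $]k,k']$ is the set of the edges of $\gamma^{k'}$ which are not in $E_k$. Disjoint intervals have disjoint blocks. For a union $I$ of intervals, let $\G_I$ be generated by $\gamma$ and by the times outside the corresponding blocks. Let $\Phi(I)$ be the differential entropy of $T(\gamma)$ given $\G_I$. It increases with $I$, and
\begin{equation}
\label{eqPhi}
\Phi(I)\leq\log\big(2e\,\EE|T(\gamma)-n|\big)\,.
\end{equation}

\emph{Step 1: $\Phi(]k,k'])\geq-C$ if $k'-k\geq n^{0.6}$.} The last $q=\lceil\log n\rceil$ edges of $\gamma^{k'}$ belong to the block. Let $e$ be one of them. Given $\gamma$ and all the other times, $t(e)$ has law $F$ conditioned to lie below a threshold. Its conditional entropy is thus at least $\EE\log(U_e/h(U_e))$, where $U_e=F([0,t(e)])$. So
$$\Phi(]k,k'])\geq-C+C\,\EE\log\min(U_e,1-U_e)\,.$$
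The variables $-\log\min(U_e,1-U_e)$ have exponential tails. By a union bound, their largest sum along a path with $q$ edges within distance $Cn$ of $0$ has mean $O(q)$. It remains to average over the $q$ choices of $e$.

\emph{Step 2: two blocks carry little information on each other.} Let $n/4\leq k\leq n/2$ and $n^{0.6}\leq r\leq n^{0.9}$. Set $I_1=\,]k,k+r]$, $I_2=\,]k+2r,k+3r]$ and $\G=\G_{I_1\cup I_2}$. Let $w_i$ be the family of the times in the block of $I_i$, and $X_i$ their sum. We claim that
\begin{equation}
\label{eqinfo}
\I(X_1;X_2\,|\,\G)\leq C+\hh(k+r,k+2r)+\hh(k-r,k)-2\hh(k-r,k+2r)\,.
\end{equation}
Let $V$ consist of the path $\pi=\gamma^{k+r}$ and of the times of the edges of $E_{k+2r}$ outside the first block. Let $\eta$ be the family of the times outside $E_{k+2r}$. After $\pi$, the geodesic is the quickest continuation which avoids the edges of $\pi$. So $\gamma$ is a function of $(V,\eta)$. Since $V$ is $\G$-measurable, the chain rule bounds the left hand side of (\ref{eqinfo}) by $\I(w_1;\eta\,|\,V)$.

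Let $p_0$ and $p_1$ be the conditional probabilities of the observed value of $\gamma^{k-r}$, given $\F_k$ and given $\F_{k+2r}$ respectively. Let $p_2$ be that of the observed value of $\gamma^{k+r}$ given $\F_{k+2r}$. Notice that $p_0$ is a function of $V$. Given $(V,w_1)$, the law of $\eta$ is its product law $P$ conditioned on the event $\{\gamma^{k+r}=\pi\}$, which has probability $p_2$.

Let $\theta=\theta(V,\eta)$ be the value of $X_1$ for which $\pi$, with its quickest continuation, ties with the best path avoiding the edges of the first block. Set $\varpi(u)=P[\theta(V,\cdot)\geq u]$. If $\gamma^{k+r}=\pi$, then $\theta\geq X_1$. Conversely, if $\theta>X_1$, the geodesic uses an edge of the block.

On $\Omega_n$ we have $T(\pi)<T(0,H_{k+2r})$. This inequality does not involve $\eta$, and it makes $\pi$ a geodesic for every $\eta$. A geodesic from $0$ which uses an edge of the block then follows $\pi$ up to $H_k$. Consequently
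\begin{equation}
\label{eqvarpi}
\varpi(X_1)\leq p_1\quad\textrm{a.s. on }\Omega_n\,.
\end{equation}
Since $P[\varpi(\theta)\leq u]\leq u$ for all $u$, the function
$$Q(V,\eta)=\sum_{j\geq0}\frac{2^{-j-1}}{2^jp_0}\,\mathbf 1_{\{\varpi(\theta)\leq2^jp_0\}}$$
has $P$-integral at most $1$. Hence $\I(w_1;\eta\,|\,V)\leq\EE\log(1/(p_2Q))$. Keeping only the first $j$ with $2^jp_0\geq\varpi(X_1)$, and using (\ref{eqvarpi}), we get
$$\I(w_1;\eta\,|\,V)\leq C+\EE\log\frac{p_0}{p_2}+2\,\EE\log^+\frac{p_1}{p_0}\,.$$
As $\EE[p_0/p_1]\leq1$, the last expectation is at most $1+\EE\log(p_1/p_0)$. This proves (\ref{eqinfo}).

\emph{Step 3: summation over the scales.} We average over the integers $k\in[n/4,n/2]$ and over the powers $r$ of $3$ in $[n^{0.6},n^{0.9}]$. There are of order $\log n$ such powers. Shifting $k$ by $O(r)$ changes an average of $\hh$ or of $\Phi$ by $o(1)$. The right hand side of (\ref{eqinfo}) then telescopes in $r$, and by (\ref{eqent}) its average is bounded.

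Given $\G$, the time $T(\gamma)$ equals $X_1+X_2$ plus a constant. Therefore
$$2\Phi(]k,k+3r])-\Phi(I_1)-\Phi(I_2)\geq\I(X_1+X_2;X_2\,|\,\G)+\I(X_1+X_2;X_1\,|\,\G)\,.$$
By Markov's inequality and Lemma \ref{lemsum}, applied to the conditional laws, the right hand side has average at least $c$. The left hand side telescopes. With Step 1, we find an interval $I$ such that $\Phi(I)\geq c\log n-C$. Inequality (\ref{eqPhi}) concludes.
\end{proof}

We define $r(\sigma)$, the distance needed to gain a time of order $\sigma$, by
$$\frac1{r(\sigma)}=\sup_{y\neq0}\frac{(\log Z_{1/\sigma}(y))^+}{|y|}\,.$$
The ratio $r(\sigma)/\sigma$ is non-decreasing. It is bounded below, because $\oT(0,y)\geq-C|y|$.

\begin{prop}
\label{proppoly}
There exists $p$ such that $r(\sigma)\leq\sigma^p$ for all large $\sigma$.
\end{prop}

\begin{proof}
Let $p\geq2$, $n=\lfloor\sigma^p\rfloor$, $\lambda=1/\sigma$ and $\kappa=\lambda/K_0$. Suppose that $r(\sigma)\geq n$. Let $C'$ bound the increments of $\ell$ along the edges, and let $\partial$ be the set of the vertices with $n\leq\ell\leq n+C'$.

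A path from $0$ to $H_{j(n+C')}$ begins with $j$ consecutive pieces whose displacements lie in $\partial$. By Jensen's inequality and Theorem \ref{thmBK},
$$\exp\big(-\kappa\,\EE T(0,H_{j(n+C')})\big)\leq\Big(\sum_{z\in\partial}\EE e^{-\kappa T(0,z)}\Big)^j.$$
Letting $j\to\infty$, we get $\sum_{z\in\partial}Z_\kappa(z)\geq e^{-C'\kappa}$. By (\ref{eqpeierls}), the terms with $|z|>Cn$ contribute $o(1)$, for $Z_\kappa$ as well as for $Z_\lambda$. So some $z\in\partial$ with $|z|\leq Cn$ satisfies $\psi_z(\kappa)\geq-C\sigma\log n$. Since $r(\sigma)\geq n$, we also have $\psi_z(\lambda)\leq C\sigma$. By (\ref{eqchen}), $\EE T(0,H_n)\leq n+C\sigma\log n$.

On the other hand, $\EE e^{-\lambda(T(0,H_n)-n)}\leq\sum_{z\in\partial}Z_\lambda(z)\leq Cn^d$. Together these bounds give $\EE|T(0,H_n)-n|\leq C\sigma\log n$. This contradicts Proposition \ref{propfluct} if $p$ is large.
\end{proof}

\subsection{Regular scales}

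Let
$$S(\sigma)=\{y\in\ZZ^d\,|\,\Delta(y)\leq\sigma,\ |y|\leq r(\sigma)\}\,.$$
We have $S(\sigma)+S(\sigma')\subset S(\sigma+\sigma')$. We say that $\sigma=2^i$ is \emph{regular} if, for all powers $K\geq1$ of $2$,
$$r(K\sigma)\leq K^{C_1}r(\sigma)\,,\qquad|S(K\sigma)|\leq K^{C_1}|S(\sigma)|\,,\qquad r(\sigma/K)\geq K^{-C_1}r(\sigma)\ \textrm{ if }K\leq\sqrt\sigma\,.$$
The function $i\mapsto\log r(2^i)+\log|S(2^i)|$ is a sum of two non-decreasing functions, and it is $O(i)$ by Proposition \ref{proppoly}. We apply the Hardy--Littlewood maximal inequality to its increments on $[I/2,4I]$, and the bound $O(i)$ beyond $4I$. This allows us to fix $C_1$ such that, for all large $I$, \emph{at least half of the $2^i$ with $I\leq i\leq2I$ are regular}.

In the rest of this section $\sigma$ is regular, $\lambda=1/\sigma$ and $r=r(\sigma)$. Each statement holds for $\sigma$ large enough, depending on its parameters. By regularity,
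\begin{equation}
\label{eqZ}
\log Z_{K\lambda}(y)\leq C_K|y|/r\,.
\end{equation}
By Jensen's inequality, $\EE[\oT(0,y)^-]\leq\sigma\log(1+Z_\lambda(y))$. So (\ref{eqchen}) and (\ref{eqZ}) give
\begin{equation}
\label{eqZDelta}
\log Z_\lambda(y)\leq C(1+|y|/r)-\Delta(y)/(2\sigma)\qquad\textrm{for }|y|\leq r^2.
\end{equation}
The vectors with $|y|\leq Lr$ and $\Delta(y)\leq j\sigma$ belong to $S((L+j)\sigma)$. Summing over $j$, we obtain for $L\geq1$
\begin{equation}
\label{eqsumZ}
\sum_{|y|\leq Lr}Z_\lambda(y)\,e^{\Delta(y)/(4\sigma)}\leq e^{CL}|S(\sigma)|\,.
\end{equation}
By the pigeonhole principle, there exists $z_0\in S(2\sigma)$ such that the set
$$B=S(\sigma)\cap(z_0-S(\sigma))$$
has at least $|S(\sigma)|^2/|S(2\sigma)|\geq c|S(\sigma)|$ elements. Its translates are called \emph{cells}. The next lemma allows us to treat a cell as a single vertex.

\begin{lem}
\label{lemconnect}
Suppose that the times are i.i.d. of law $F$ on a set $\Sigma$ of edges, and fixed elsewhere. Let $\tau(z)=\inf_{o\in A}(s_o+T(o,z))$, where $A$ is a set of vertices and the numbers $s_o$ are bounded. Let $U$ be a finite set and $v$ a vertex such that $\EE[\oT_\Sigma(z,v)^+]\leq D$ for all $z\in U$. Then, for all $u$,
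$$\PP\Big[\min_U(\tau-\ell)\leq u\Big]\leq2\,\PP\big[\tau(v)-\ell(v)\leq u+2D+C\big]\,.$$
The same holds for $\tau+\ell$ if $\EE[\oT_\Sigma(v,z)^+]\leq D$ for all $z\in U$.
\end{lem}

\begin{proof}
We let the set $\{\tau\leq s\}$ grow until it contains a vertex $z\in U$ with $\tau(z)-\ell(z)\leq u$. We condition on the growth up to this stopping time, and call $\mathcal R$ the set reached. The edges with no endpoint in $\mathcal R$ keep their law. An edge $e\in\Sigma$ which leaves $\mathcal R$ from a vertex $w$ is conditioned only on $\tau(w)+t(e)>\tau(z)$. By (\ref{eqres}), its overshoot $\tau(w)+t(e)-\tau(z)$ has bounded mean.

Resample the edges of $\Sigma$ which touch $\mathcal R$, and take the quickest path in $\Sigma$ from $z$ to $v$ for the new times. It is independent of the overshoots. Follow it from its last vertex in $\mathcal R$. We see that $\tau(v)-\ell(v)-u$ is at most its new excess plus one overshoot (none if $v\in\mathcal R$). Markov's inequality concludes. The last assertion is the first one for $-\ell$.
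\end{proof}

We apply Lemma \ref{lemconnect} twice with $D=\sigma$. We first move the end of a path from $x'+B$ to $x'+z_0$, and then its origin from $x+B$ to $x$. Integrating over $u$, we obtain
\begin{equation}
\label{eqcell}
\EE\Big[\max_{v\in x+B,\ v'\in x'+B}e^{-K\lambda\oT(v,v')}\Big]\leq C_K\,Z_{K\lambda}(x'-x+z_0)\,.
\end{equation}

\begin{lem}
\label{lemchain}
Let $L\geq1$. The suprema below run over the paths $\pi$ from $0$ and over their decompositions into $N$ consecutive, possibly trivial, pieces with displacements $|y_i|\leq Lr$. For all $N\geq1$,
\begin{align}
\EE\sup e^{-\lambda\oT(\pi)}&\leq\Big(\frac C{|B|}\sum_{|y|\leq(L+2)r}Z_\lambda(y)\Big)^N,\label{eqchain1}\\
\EE\sup\exp\Big(-\lambda\oT(\pi)+\frac1{4\sigma}\sum_i\Delta(y_i+2z_0)\Big)&\leq e^{CLN}.\label{eqchain2}
\end{align}
\end{lem}

\begin{proof}
Each of the $N+1$ endpoints of the pieces lies in exactly $|B|$ cells. So a supremum is at most $|B|^{-N-1}$ times the sum, over $x_0\in-B$ and $x_1,\dots,x_N$, of the supremum restricted to endpoints in the cells $x_i+B$. For such endpoints, $y_i'=x_i-x_{i-1}+z_0$ belongs to $y_i+B+(z_0-B)$. Hence $|y_i'|\leq(L+2)r$ and $\Delta(y_i+2z_0)\leq\Delta(y_i')+2\sigma$. We apply Theorem \ref{thmBK} and (\ref{eqcell}), and we sum over the $y_i'$. For (\ref{eqchain2}) we also use (\ref{eqsumZ}).
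\end{proof}

\begin{prop}
\label{propb}
We have $r\geq c\sigma^{3/2}$. There exists $b\in S(C\sigma)$ with $\ell(b)\geq cr$ such that, for every $K\geq1/c_0$,
\begin{equation}
\label{eqamp}
\log Z_{K\lambda}(b)\geq c_0K^2-1\,.
\end{equation}
Moreover, for every $K\geq1$ there exist $M$ and $c_K>0$, independent of $\sigma$, such that
$$\PP\big[\oT_{U_0}(0,b)\leq-K\sigma\big]\geq c_K\,,\quad\textrm{where}\quad U_0=\{z\,|\,z+2z_0\in S(M\sigma),\ b-z+2z_0\in S(M\sigma)\}\,.$$
\end{prop}

\begin{proof}
Let $L\geq2$, and suppose that $\log Z_\lambda(y)\leq1$ whenever $|y|\leq(L+2)r$. We use this bound when $\Delta(y)\leq CL\sigma$, and (\ref{eqsumZ}) otherwise. The right hand side of (\ref{eqchain1}) is then at most $(CL^{C_1})^N$. By (\ref{eqpeierls}), the geodesics from $0$ to $Y$ with more than $C|Y|$ edges contribute at most a constant to $Z_\lambda(Y)$. The others can be cut into $N\leq1+C|Y|/(Lr)$ pieces. So
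$$\log Z_\lambda(Y)\leq C\big(1+|Y|/(Lr)\big)\log L\qquad\textrm{for all }Y.$$
Since $Z_\lambda$ is supermultiplicative, this implies $1/r\leq C\log L/(Lr)$, which is false for a large constant $L$. Hence there is $b$ with $|b|\leq Cr$ and $\log Z_\lambda(b)\geq1$.

The definition of $r$ gives $|b|\geq r$, and (\ref{eqZDelta}) gives $b\in S(C\sigma)$. If $|b|\leq\sigma^{3/2}$, Theorem \ref{thmKA} would give $Z_\lambda(b)\leq1+o(1)$. So $r\geq c\sigma^{3/2}$, and $\ell(b)\geq\mu(b)-\Delta(b)\geq cr$. Since $\psi_b(\lambda)\geq\sigma$ and $\psi_b(0)\leq0$, Lemma \ref{lemchen} gives (\ref{eqamp}).

Given $K$, use (\ref{eqamp}) to choose $K'$ such that $Z_{K'\lambda}(b)\geq2e^{KK'}$. By (\ref{eqZ}), $Z_{2K'\lambda}(b)$ is bounded. The Paley--Zygmund inequality yields $\PP[\oT(0,b)\leq-K\sigma]\geq2c_K$ for some $c_K>0$. The geodesic has at most $Cr$ edges with probability $1-o(1)$. By (\ref{eqchain2}) with $N=2$, the probability that it has negative excess and visits a vertex outside $U_0$ is at most $Ce^{-M/4}+o(1)$. This is less than $c_K$ for $M$ large.
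\end{proof}

\section{Convexity of the limit shape}
\label{secconv}

\subsection{Caps}

For $\eps\geq0$, consider the cap $\K(\eps)=\{x\in\RR^d\,|\,\ell(x)=1,\ \mu(x)\leq1+\eps\}$. Let $\omega(\eps)$ be its Euclidean diameter. We set $\eps(\sigma)=\sigma/r(\sigma)$, which is a non-increasing function of $\sigma$.

\begin{prop}
\label{propshrink}
There exists $A>1$ such that, for every $\ell$ and every regular $\sigma\geq A$,
$$\omega(\eps(\sigma)/A)\leq(1-1/A)\,\omega(\eps(\sigma))\,.$$
\end{prop}

\begin{proof}[Proof of Proposition \ref{propconv}]
For $\sigma$ regular and large, (\ref{eqamp}) gives $\eps(\sigma/K)\geq cK\eps(\sigma)$. We fix $K$ so that $cK\geq A$. Between $2^I$ and $2^{2I}$ we can select $cI$ regular scales whose successive ratios are at least $K$. By Proposition \ref{propshrink}, $\omega(\eps(\cdot))$ is multiplied by at most $1-1/A$ from each of them to the next. So $\omega(\eps(2^{2I}))\leq Ce^{-cI}$. By Proposition \ref{proppoly}, $\eps(2^{2I})\geq e^{-CI}$. Hence $\omega(\eps)\leq C\eps^\alpha$ for all $\eps\leq1$, for some $\alpha\in\,]0,1]$, uniformly in $\ell$.

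Let $\eps=(\mu(x)+\mu(y)-\mu(x+y))/\mu(x)$. We may suppose that $\eps\leq1/2$. Choose $\ell$ with $\ell(x+y)=\mu(x+y)$. Then $\ell(x)\geq(1-\eps)\mu(x)$, so both $x/\ell(x)$ and $\widehat{x+y}$ belong to $\K(2\eps)$. As $|x/\ell(x)-\hat x|\leq C\eps$, the proposition follows.
\end{proof}

We prove Proposition \ref{propshrink} by contradiction. Suppose that it fails along a sequence $(A,\ell,\sigma)$ with $A\to\infty$. The notation $o(1)$ refers to this sequence. We keep the notation $\lambda,r,b,z_0,B$, and we write $\eps=\sigma/r=o(1)$.

Let $\xi^-,\xi^+$ realize the diameter of $\K(\eps/A)$. Let $\zeta$ be the linear form which, on $\{\ell=1\}$, gives the coordinate of the orthogonal projection on the line $(\xi^-\xi^+)$, normalized by $\zeta(\xi^\pm)=\pm1$. Exchanging $\xi^-$ and $\xi^+$ if necessary, we have $\zeta(b)\leq0$. Thus
\begin{equation}
\label{eqb}
(\ell-\zeta)(b)\geq cr\,.
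\end{equation}
The two functions $s\mapsto\max_{\K(s)}\pm\zeta$ are concave and non-decreasing. They are at least $1$ at $\eps/A$ and at most $1+4/A$ at $\eps$. So they are bounded by $1+4/A+8s/(A\eps)$ for all $s$. It follows that, for some $\eta=o(1)$,
\begin{equation}
\label{eqflat}
\forall y\in\RR^d\,,\quad|\zeta(y)|\leq(1+\eta)\ell(y)+\frac\eta\eps(\mu-\ell)(y)\,.
\end{equation}
For $\ell(y)\geq0$, this comes from homogeneity and continuity. For $\ell(y)<0$, we apply that case to $y-\ell(y)\xi$ with $\xi\in\K(0)$, and we increase $\eta$ by $4\eps$.

Let $\nu$ be the maximum of $\ell+\eps\zeta$ on $\B(0,1)$. By (\ref{eqflat}) and by evaluation at $\xi^+$, we have $\nu=1+\eps+o(\eps)$. We set
$$\ell'=(\ell+\eps\zeta)/\nu\,,\qquad H'_k=\{\ell'\geq k\}\,.$$
By (\ref{eqflat}), the norm of $\ell'-\ell$ is $o(1)$. Moreover $|\zeta|\leq C_Mr$ and $|\ell'-\ell|\leq C_M\sigma$ on $S(M\sigma)$.

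\subsection{Crossing a strip}

Let $n\in[r^4,3r^4]$ and let $\gamma$ be the geodesic from $0$ to $H'_n$. Let $k$ be uniform in $[r^4/4,r^4/2]$ and independent of the passage times. The \emph{crossing} of level $k$ is the part of $\gamma$ between its first vertex in $H'_k$ and the first vertex from which it stays in $H'_k$.

\begin{lem}
\label{lemlevel}
\begin{itemize}
\item[(i)] The mean number of edges in the crossing of level $k$ is $o(\sigma)$.
\item[(ii)] There is a constant $J$ such that, for every fixed $R$, the following holds with probability $1-o(1)$. Every part of $\gamma$ which has at most $Rr$ edges and meets $\{|\ell'-k|\leq Rr\}$ has a displacement $y$ with $(\ell-\zeta)(y)\leq Jr$.
\end{itemize}
\end{lem}

\begin{proof}
We work on $\Omega_n$. Then $|\gamma|\leq Cn$ and $|T(\gamma)-n|\leq C\sqrt n\log^2n$.

(i) Here the excess is measured with $\ell'$. For $L\geq\log^3n$, let $s$ be the number of edges in the union of all the crossings having at least $L$ edges. Some edge disjoint subfamily of these crossings covers at least $s/2$ edges, and it has at most $s/L$ members. The form $\ell'$ varies by $O(1)$ between the ends of a crossing, so their total excess is at least $cs$. By the Cauchy--Schwarz inequality, the remaining parts of $\gamma$ have total excess at least $-C\sqrt{(1+s/L)n}\,\log^2n$. Therefore
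$$s\leq C\sqrt{(1+s/L)n}\,\log^2n\,.$$
If $s>0$ then $s\geq L$, so $s\leq Cn\log^4n/L$. A non-trivial crossing of level $k$ contains an edge which straddles this level. So the crossing of the random level has at least $L$ edges with probability at most $Cs/n$. Summing over $L\leq Cn$ gives a mean $O(\log^5n)$, which is $o(\sigma)$.

(ii) The endpoint $Y$ of $\gamma$ satisfies $\mu(Y)=n+o(\eps n)$ and $\ell(Y)+\eps\zeta(Y)\geq\nu n$. With (\ref{eqflat}), this gives $(\mu-\ell)(Y)=o(\eps n)$. Hence
\begin{equation}
\label{eqY}
\oT(\gamma)=o(\eps n)\,,\qquad(\ell-\zeta)(Y)\leq o(n)\,.
\end{equation}
Fix $L\geq R$ and let $N'=\lceil n/(Lr)\rceil$. Call a part of $\gamma$ \emph{deviant} if it has at most $Rr$ edges and $(\ell-\zeta)(y)>Jr$. Suppose that there are $N'$ edge disjoint deviant parts. We complete them into a decomposition of $\gamma$ into $N=C_2N'$ pieces with at most $Lr$ edges, where $C_2$ does not depend on $L$. By (\ref{eqchain2}) and (\ref{eqY}), with probability $1-o(1)$ all such decompositions satisfy $\sum_i\Delta(y_i+2z_0)\leq CLN\sigma$. Applying (\ref{eqflat}) to $y_i+2z_0$, we get
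$$\sum_i\big((\zeta-\ell)(y_i)\big)^+\leq\sum_i\Big(Cr+C\eta Lr+\frac\eta\eps\Delta(y_i+2z_0)\Big)\leq(C_3+o(1))Nr\,,$$
where $C_3$ does not depend on $L$. With $J=C_2C_3+2$ we obtain $(\ell-\zeta)(Y)\geq N'r\geq n/L$. This contradicts (\ref{eqY}).

So a maximal family of edge disjoint deviant parts has fewer than $N'$ members, and every deviant part meets one of them. The levels within distance $Rr$ of a deviant part thus form a set of measure at most $CRrN'$. Their probability is $O(R/L)$, and $L$ is arbitrary.
\end{proof}

\begin{lem}
\label{lemstrip}
Let $u,v$ be vertices of a strip $\mathcal S=\{s\leq\ell'<s'\}$ with $s'-s\geq C$. They are joined in $\mathcal S$ by a path with $|v-u|$ edges. If $v-u\in S(M\sigma)$, then $\EE[\oT_{\mathcal S}(u,v)^+]\leq C_M\sigma$.
\end{lem}

\begin{proof}
For the first assertion we order the steps greedily. As long as there remain steps which increase $\ell'$ and steps which decrease it, one of them keeps us in $\mathcal S$. After that, $\ell'$ is monotone up to $v$.

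For the second assertion we work on $\Omega_r$ translated by $u$. Consider the unrestricted geodesic from $u$ to $v$. Let $v_1$ be the vertex just before its first visit to $H'_{s'}$, or $v$ if there is no such visit. Let $u_1$ be the vertex just after its last visit to $\{\ell'<s\}$ before $v_1$, or $u$ if there is none. Between $u_1$ and $v_1$ the geodesic stays in $\mathcal S$. So
$$\oT_{\mathcal S}(u,v)\leq\oT(u,v)+C(|u_1-u|+|v-v_1|+\sigma)\,.$$
Since $\ell'(u_1-u)\leq C$, we have $\oT(u,u_1)\geq2c|u_1-u|-C\sigma$. We replace $u_1$ by a nearest point $w$ of the grid $u+\sigma\ZZ^d$, which changes the excesses by at most $C\sigma$. This gives
$$c|u_1-u|\leq\oT(u,v)+C\sigma+\max_w\big(-\oT(w,v)-c|w-u|\big)\,,$$
where $w$ runs over the points of the grid with $|w-u|\leq C_Mr$. By Jensen's inequality and (\ref{eqZ}), the positive part of this maximum has mean at most
$$\sigma\log\Big(1+\sum_we^{-c|w-u|/\sigma}Z_\lambda(v-w)\Big)\leq C_M\sigma\,.$$
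The same argument applies to $|v-v_1|$.
\end{proof}

\subsection{Insertion of a slab}

\begin{proof}[Proof of Proposition \ref{propshrink}]
We choose a large $K$, and take $M$, $c_K$ and $U_0$ from Proposition \ref{propb}. We then choose a large integer $m$, and finally go far along the sequence. Constants written $C$ do not depend on $K$, $M$ or $m$.

\emph{Step 1: the insertion.} Let $y=3mb+4z_0$. By Theorem \ref{thmKA}, $|\EE T(0,H'_n)-n|\leq C\sqrt n\log^2n$. Summing the increments along a progression of step $\ell'(y)$, we find $n\in[r^4,2r^4]$ such that, with $H=H'_{n+\ell'(y)}$,
\begin{equation}
\label{eqincr}
\EE T(0,H)-\EE T(0,H'_n)\geq\ell'(y)-1\,.
\end{equation}
Let $t^0$ be a family of i.i.d. times, $\gamma^0$ its geodesic from $0$ to $H'_n$, and $k$ a random level as above. Let $x$ and $x'$ be the first and last vertices of the crossing of level $k$ by $\gamma^0$. Let $T_-$ and $T_+$ be the passage times of $\gamma^0$ before $x$ and after $x'$.

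We build new times $t$ as follows. The edges with an endpoint outside $H'_k$ keep their times $t^0$. The times $t^0$ of the edges inside $H'_k$ are translated by $y$. The edges of the remaining slab $\Sigma$ receive fresh independent times. \emph{The family $t$ is i.i.d. of law $F$, and independent of $k$.} Let $\gamma$ be its geodesic from $0$ to $H$. We set
$$x''=x'+y\,,\qquad p=x+mb+2z_0\,,\qquad U=\bigcup_{0\leq i<m}(p+ib+U_0)\,.$$
For $m$ large, $U$ lies in the slab, at distance at least $cmr$ from its sides.

A vertex $z\in p+ib+U_0$ is reached from $x$ by $m+i$ steps equal to $b$ and one step in $S(M\sigma)$. From $z$, we reach $x+y$ by one step in $S(M\sigma)$ and $2m-i-1$ steps equal to $b$. We apply Lemma \ref{lemstrip} to each step. We stop at a vertex of the strip within distance $C$ of $x+y$, and join it to $x''$ by a shortest path. For $m$ large in terms of $M$, and conditionally on $(t^0,k)$, we obtain
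\begin{equation}
\label{eqconn}
\forall z\in U\,,\quad\EE[\oT_\Sigma(x,z)^+]+\EE[\oT_\Sigma(z,x'')^+]\leq C(m\sigma+|x-x'|)\,.
\end{equation}
The cost of the insertion is
$$W=T(0,H)-T_--T_+-\ell(x''-x)\,.$$
Clearly $W\leq\oT_\Sigma(x,x'')$. By (\ref{eqconn}) and Lemma \ref{lemlevel} (i), $\EE W^+\leq Cm\sigma$. By (\ref{eqincr}), $\EE W\geq\ell'(y)-\ell(y)-1-C\EE|x-x'|\geq-Cm\sigma$. Hence
\begin{equation}
\label{eqW}
\EE|W|\leq Cm\sigma\,.
\end{equation}

\emph{Step 2: $U$ cannot be reached too early.} Define
$$W_-=\min_{z\in U}\big(T(0,z)-\ell(z-x)\big)-T_-\,,\qquad W_+=\min_{z\in U}\big(T(z,H)-\ell(x''-z)\big)-T_+\,.$$
We have $W\leq T(0,x'')-\ell(x''-x)-T_-$ and $W\leq T(x,H)-\ell(x''-x)-T_+$. We condition on $(t^0,k)$ and apply Lemma \ref{lemconnect}, with the bound (\ref{eqconn}), on the event $|x-x'|\leq\sigma$. This gives $\PP[W_\pm\leq u]\leq2\PP[W\leq u+Cm\sigma]+o(1)$ for all $u$. By (\ref{eqW}), there is a constant $C_4$ such that
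\begin{equation}
\label{eqlow}
\PP\big[\min(W,W_-+W_+)\geq-C_4m\sigma\big]\geq0.9\,.
\end{equation}

\emph{Step 3: a quick path in the slab.} Let $\Gamma$ be the quickest path in $U$ from $p$ to $p+mb$. Let $\QQ$ be the measure $\PP$ conditioned on $\{\oT(\Gamma)\leq-Km\sigma\}$. Given $(t^0,k)$, this event is decreasing. Its conditional probability is constant, and it is at least $c_K^m$ by the Harris inequality. Under $\QQ$, the law of $(t^0,k)$ is thus unchanged, and (\ref{eqconn}) still holds. Since $W\leq\oT_\Sigma(x,p)+\oT(\Gamma)+\oT_\Sigma(p+mb,x'')$, there is a constant $C_5$ such that
\begin{equation}
\label{equp}
\QQ\big[W\leq(C_5-K)m\sigma\big]\geq0.9\,.
\end{equation}

Given $(t^0,k)$, the path $\Gamma$ and its times, the other times of $\Sigma$ are i.i.d. conditioned on an increasing event, namely the optimality of $\Gamma$. By the Harris inequality, they dominate i.i.d. times. We also resample the times on $\Gamma$. This defines under $\QQ$ a family $\tilde t$ such that $\tilde t\leq t$ outside $\Gamma$, and such that $(t^0,k,\tilde t)$ has the law of $(t^0,k,t)$ under $\PP$. Let $\widetilde W$ and $\widetilde W_\pm$ be the corresponding variables.

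If $\gamma$ does not meet $\Gamma$, then $W\geq\widetilde W$. Otherwise, let $z$ and $z'$ be the first and last vertices of $\gamma$ on $\Gamma$. Before $z$ and after $z'$, the path $\gamma$ uses no edge of $\Gamma$. So
\begin{equation}
\label{eqtouch}
W\geq\widetilde W_-+\widetilde W_++\oT(z,z')\,.
\end{equation}

\emph{Step 4: the geodesic cannot follow $\Gamma$.} We claim that
\begin{equation}
\label{eqshort}
\QQ\big[\gamma\textrm{ meets }\Gamma\textrm{ and }\oT(z,z')\leq-m\sigma\big]\leq0.1\,.
\end{equation}
As $m$ is fixed, the events of $\PP$-probability $o(1)$ have $\QQ$-probability $o(1)$. We may thus suppose that $\Omega_n$ holds for $t$, so that the geodesic from $z$ to $z'$ has at most $C(|z-z'|+r)\leq Cmr$ edges. We may also suppose that $\gamma$ satisfies Lemma \ref{lemlevel} (ii) with $R=Cm$.

Write $z\in p+ib+U_0$ and $z'\in p+i'b+U_0$, and let $j_M$ be a large constant depending on $M$. If $i'-i>j_M$, then $(\ell-\zeta)(z'-z)>Jr$ by (\ref{eqb}), which is excluded. If $i-i'>j_M$, then $\ell(z'-z)\leq0$, so $\oT(z,z')\geq0$.

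There remains the case $|i-i'|\leq j_M$. The geodesic from $z$ to $z'$ then stays in $\Sigma$, whose times are independent of $p$. Since $U_0-B+3z_0\subset S((M+1)\sigma)$, we have $|U_0-B|\leq C_M|B|$. Each of $z,z'$ lies in $|B|$ cells. We sum (\ref{eqcell}) over the cells which meet the two translates of $U_0$, divide by $|B|^2$, and use (\ref{eqZ}). For every $K'$, the $\PP$-probability that some such pair satisfies $\oT_\Sigma(z,z')\leq-m\sigma$ is then at most $C_{K',M}\,m\,e^{-K'm}$. Choose $K'$ with $e^{-K'}\leq c_K/2$. The corresponding $\QQ$-probability is at most $C_{K',M}\,m\,2^{-m}$. This proves (\ref{eqshort}) for $m$ large.

Combining (\ref{eqlow}), (\ref{eqtouch}) and (\ref{eqshort}), we obtain $\QQ[W\geq-(C_4+1)m\sigma]\geq0.8$. This contradicts (\ref{equp}) as soon as $K>C_4+C_5+1$.
\end{proof}

\end{document}
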